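\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\vol}{\operatorname{vol}}

\title{A classification of infinite staircases for\\ rational surfaces and convex toric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Magill, Pires and Weiler determined which one-point blowups of $\CP^2$ have an infinite staircase in their ellipsoid embedding function. We treat all blowups of $\CP^2$ and all convex toric domains. We prove the conjecture of Cristofaro-Gardiner--Holm--Mandini--Pires in full: a rational convex toric domain with an infinite staircase comes from a reflexive polygon. With no rationality assumption, we show that a staircase never accumulates at a rational number, and we give necessary and sufficient conditions for ascending and for descending staircases. The criterion known for Hirzebruch surfaces turns out to hold for polydisks and to fail for a two-point blowup. We also construct a domain with infinite weight expansion that has an infinite staircase.
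\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $E(x,y)=\{\pi|z_1|^2/x+\pi|z_2|^2/y<1\}\subset\C^2$. The \textbf{ellipsoid embedding function} $c_X(z)$, $z\ge1$, of a symplectic four-manifold $X$ is the infimum of those $\lambda$ for which $E(1,z)$ embeds symplectically in $\lambda X$. It has an \textbf{infinite staircase} if it has infinitely many nonsmooth points.

By a \textbf{target} we mean $\CP^2$ or one of its symplectic blowups, a product $\CP^1\times\CP^1$, or a convex toric domain. As in \cite{CGMM}, the latter is the moment map preimage of any compact convex $\Omega\subset\R^2_{\ge0}$ with nonempty interior. A target has a \textbf{weight vector} $\omega=(b;b_1,b_2,\dots)$, given by its blowup sizes or by the negative weight expansion of $\Omega$. It has \textbf{finite type} if $\omega$ is finite, and is \textbf{rational} if moreover $\omega$ is proportional to an integer vector. Two targets are \textbf{equivalent} if their weight vectors differ by Cremona moves and by zero entries. Equivalent targets have the same function $c_X$, and the same perimeter and volume
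\[
P=3b-\sum b_i,\qquad V=b^2-\sum b_i^2 .
\]
We always have $c_X(z)\ge\vol(z):=\sqrt{z/V}$. When $P\ge2\sqrt V$, define $0<\alpha\le\beta$, the \textbf{accumulation point} $a$, and the \textbf{staircase obstruction} $O(X)$ by
\[
\alpha+\beta=P,\qquad\alpha\beta=V,\qquad a=\beta/\alpha,\qquad O(X)=c_X(a)-\vol(a)=c_X(a)-1/\alpha .
\]
The accumulation point theorem (\cite[Theorem 1.13, Section 1.3]{AADT}, and \cite{CGMM} in infinite type) says that if $c_X$ has an infinite staircase, then $a$ is defined, $O(X)=0$, and the nonsmooth points converge to $a$. The staircase is \textbf{ascending} if infinitely many of them lie below $a$, and \textbf{descending} if infinitely many lie above.

McDuff and Schlenk \cite{MS} found the first staircase, for the ball. Cristofaro-Gardiner, Holm, Mandini and Pires \cite[Theorem 1.19]{AADT} showed that the six vectors
\begin{equation}\label{eq:six}
(3),\quad(3;1),\quad(3;1,1),\quad(3;1,1,1),\quad(3;1,1,1,1),\quad(4;2,2)
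\end{equation}
have staircases. They conjectured that a rational convex toric domain with a staircase has a reflexive moment polygon, up to scale \cite[Conjecture 1.23]{AADT}. This was known for integral polydisks \cite{CFS} and for ellipsoids \cite{CGspecial}. Magill, Pires and Weiler \cite{MPW}, building on \cite{ICERM,MM,MMW}, proved it for the Hirzebruch surfaces $H_b$, whose weight vector is $(1;b)$. Our first result is the whole conjecture.

\begin{thm}\label{thm:rational}
A rational target has an infinite staircase if and only if it is equivalent, up to scale, to one of the vectors \eqref{eq:six}. In particular, the moment polygon of a rational convex toric domain with an infinite staircase is reflexive, up to scaling and translation.
\end{thm}

Irrational targets with staircases are plentiful \cite{usher,MMW,SPUR,CGMM}. It is proved in \cite{MPW} that $H_b$ has one exactly when $a$ is irrational and $O(H_b)=0$; Magill \cite{Mag} has since recast this in terms of almost toric diagrams. Our second result gives a criterion for every target. Call $X$ \textbf{monotone} if it is equivalent to a multiple of $(3;1^{\times n})$ or $(4;2,2)$, and put
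\[
Z_{\alpha,\beta}=\left(\alpha+\tfrac\beta2;\ \tfrac\beta2,\tfrac\alpha2,\tfrac\alpha2,\tfrac\alpha2,\tfrac\alpha2\right).
\]

\begin{thm}\label{thm:main}
Let $X$ be any target. If $c_X$ has an infinite staircase, then $a$ is irrational and $O(X)=0$. Conversely, assume that $a$ is irrational and $O(X)=0$.
\begin{itemize}
\item[\rm(i)] There is an ascending staircase if and only if $c_X$ is not constant on any interval $(a-\epsilon,a]$.
\item[\rm(ii)] There is a descending staircase if and only if $c_X(z)/z$ is not constant on any interval $[a,a+\epsilon)$, and $X$ is neither monotone nor equivalent to $Z_{\alpha,\beta}$.
\end{itemize}
\end{thm}

The irrationality of $a$ answers a question raised in \cite{MPW,CGMM}. Irrational ellipsoids show that extra conditions are needed in infinite type \cite{CGMM}. For finite toric blowups of $\CP^2$, the expectation in \cite[Remark 1.2.2]{MPW} was that none are needed. We find where this expectation first fails.

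\begin{thm}\label{thm:rank}
\begin{itemize}
\item[\rm(i)] A polydisk, like a Hirzebruch surface, has an infinite staircase if and only if $a$ is irrational and $O(X)=0$.
\item[\rm(ii)] Let $s=(3-\sqrt5)/2$. The toric two-point blowup $(8+s;4+s,1+s)$ has $a=(16+s)/3$ and $O(X)=0$, but it has no infinite staircase.
\end{itemize}
\end{thm}

Our last result answers another question of Cristofaro-Gardiner, Magill and McDuff \cite{CGMM}.

\begin{thm}\label{thm:infinite}
There is a convex toric domain of infinite type with an infinite staircase.
\end{thm}

\subsection{Proofs of Theorems \ref{thm:rational} and \ref{thm:main}}

We state five intermediate results and deduce the first two theorems from them. The first extends results for $E(3,4)$ in \cite{CGspecial} and for Hirzebruch surfaces in \cite{ICERM,MPW}.

\begin{thm}\label{thm:norat}
If $a$ is rational, then $c_X$ has no infinite staircase.
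\end{thm}

Let $U=\{(x,y):0<x\le y,\ x\,c_X(y/x)\le1\}$, so that $O(X)=0$ means $\nu_0:=(\alpha,\beta)\in U$. In finite type we always blow down exceptional classes of area zero first, and $K$ denotes the canonical class of the resulting surface.

In Section \ref{ss:corner} we define \textbf{perfect curves}. Each has a class $C$, an area $t=\omega\cdot C$, and a \textbf{center} $p/q$ in lowest terms, which satisfy
\begin{equation}\label{eq:perfect}
C^2=pq-1,\qquad -K\cdot C=p+q,\qquad \min(px,qy)\le t\ \text{ on }U .
\end{equation}
For the next four statements, assume that $a$ is irrational and $O(X)=0$. A perfect curve is \textbf{left tight} if $p/q<a$ and $t=p\alpha$, and \textbf{right tight} if $p/q>a$ and $t=q\beta$. The key hypothesis is that curves on the right are uniformly far from tight:
\begin{equation}\tag{$*$}
\text{for some }\theta>0,\quad t-q\beta\ge\theta\,(p\alpha-q\beta)\ \text{ for all perfect curves with } a<p/q\le a+2 .
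\end{equation}

\begin{prop}\label{prop:tight}
{\rm(i)} If there is no ascending staircase, then there is a left tight curve.
{\rm(ii)} If there is no descending staircase and no right tight curve, then $X$ has finite type and $(*)$ holds.
\end{prop}

\begin{thm}\label{thm:structure}
Suppose that $X$ has finite type and $(*)$ holds. Then there are finitely many tight curves, and their classes $C_1,\dots,C_r$ satisfy
\begin{equation}\label{eq:structure}
\omega=\kappa\Big(-K+\sum_{k=1}^r\lambda_kC_k\Big)\qquad\text{for some }\kappa>0,\ \lambda_k\ge0 .
\end{equation}
\end{thm}

\begin{thm}\label{thm:desc}
Suppose that $X$ has finite type, has no right tight curve, and satisfies \eqref{eq:structure} with $r\ge1$. Then either there is a descending staircase, or $r=1$, $K^2=4$ and $X$ is equivalent to $Z_{\alpha,\beta}$.
\end{thm}

\begin{prop}\label{prop:nodesc}
Monotone targets and the targets $Z_{\alpha,\beta}$ have no descending staircase.
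\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
The vectors \eqref{eq:six} have staircases by \cite{AADT}. Conversely, let $\omega$ be integral and have a staircase. Then $O(X)=0$, and $a$ is irrational by Theorem \ref{thm:norat}. Hence $\alpha=P/(1+a)$ and $\beta$ are irrational, so no curve is tight.

We verify $(*)$. Put $\varepsilon=t-q\beta>0$ and $\sigma=p\alpha-q\beta\le2q\alpha$. The product $(t-q\alpha)\varepsilon=t^2-Ptq+Vq^2$ is a positive integer, so $t\varepsilon\ge1$. The Hodge index inequality $V(pq-1)\le t^2$ gives
\[
q\beta\sigma=Vpq-q^2\beta^2\le t^2-q^2\beta^2+V\le(2+V)\,t\varepsilon .
\]
If $t\le2q\beta$, then $\sigma\le(4+2V)\varepsilon$. Otherwise $\varepsilon>q\beta\ge\sigma/2$. Thus $(*)$ holds.

Theorem \ref{thm:structure} now gives $\omega=-\kappa K$, and $K^2=P^2/V>4$ leaves only the list \eqref{eq:six}. Scale so that $\kappa=1$. The original weights are then integers and $P=V$. So $\Omega$ is a translate of a lattice polygon with $P$ boundary lattice points and area $P/2$. By Pick's formula it has exactly one interior lattice point.
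\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion follows from the accumulation point theorem and Theorem \ref{thm:norat}. Recall that $c_X$ is nondecreasing and $c_X(z)/z$ is nonincreasing. By \eqref{eq:perfect}, a left tight curve therefore forces $c_X=1/\alpha$ just below $a$, and a right tight curve forces $c_X=z/\beta$ just above $a$. So (i) follows from Proposition \ref{prop:tight}(i).

The conditions in (ii) are necessary by Proposition \ref{prop:nodesc}. Suppose that they hold and that there is no descending staircase. No curve is right tight, so Proposition \ref{prop:tight}(ii) and Theorem \ref{thm:structure} give \eqref{eq:structure}. Since $X$ is not monotone, $r\ge1$. This contradicts Theorem \ref{thm:desc}.
\end{proof}

\subsection{Future directions}

We do not give an explicit description of the set of weight vectors with $O(X)=0$, as \cite{MMW,MPW} do for $H_b$. Magill \cite{Mag} conjectures a description by triangular limits of almost toric diagrams. The rulings of Section \ref{ss:structure} may help to produce such diagrams.

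\subsection{Outline of the paper}

Section \ref{s:review} translates the embedding problem into one about curves on blowups of a nodal anticanonical divisor. Section \ref{s:rat} treats rational accumulation points and Section \ref{s:irr} irrational ones; the two are independent. Sections \ref{s:exceptions} and \ref{s:infinite} contain the examples, and a numerical lemma is proved in Appendix \ref{app}.

Several tools come from earlier work. Weighted blowups at the node of an anticanonical curve are used in \cite{DHKRS,MSi,Evans}. Generic anticanonical pairs and piecewise linear functions on their fans are from \cite{GHK}. Inequality \eqref{eq:error} is a form of the error vector estimate of \cite{MS}, and Lemma \ref{lem:perimeter} is a version of the perimeter obstruction of \cite{CGMM}. Tight curves play the role of the blocking classes of \cite{ICERM} at the ends of their blocked intervals.

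\section{Which curves obstruct ellipsoid embeddings?}\label{s:review}

\subsection{Review of exceptional classes}

Vectors $(b;c_1,\dots,c_N)$ carry the product $bb'-\sum c_ic_i'$. A \textbf{Cremona move} permutes the $c_i$, or adds $b-c_1-c_2-c_3$ to each of the first four entries. The \textbf{exceptional classes} are the vectors equivalent to $(0;-1)$. They have square $-1$ and pair to $1$ with $(3;1,\dots,1)$. Let $\Kk$ be the Cremona invariant cone of vectors that have $b\ge0$, nonnegative square, and nonnegative product with each exceptional class.

For $\nu=(x,y)$, let $\bw(\nu)$ list the sides of the squares in the greedy decomposition of an $x\times y$ rectangle. Then $\sum w_i^2=xy$. The sum $\sum w_i$ is $x+y$ if $y/x$ is irrational, and is $x+y-g$ if $\nu=g(q,p)$ with $p,q$ coprime. We use the following facts; see \cite{Mc09,MS,CG,AADT,CGMM} for (R1) and (R2), and \cite{Hut,Mc11,CG} for (R3).

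\begin{itemize}
\item[(R1)] The function $c_X$ is continuous, and $\nu\in U$ if and only if all finite truncations of $(\omega,\bw(\nu))$ lie in $\Kk$. Equivalently, $c_X$ is the supremum of $\vol$ and the obstructions $\mu_\bE(z)=\bm\cdot\bw(1,z)/t$, where $\bE=(C,\bm)$ is exceptional and $t=\omega\cdot C>0$.
\item[(R2)] It suffices to use classes in which $C$ and $\bm$ are ordered. On an interval where such a $\mu_\bE$ exceeds $\vol$, it is linear apart from at most one break point, which is rational.
\item[(R3)] Let $N_\nu(t)=\#\{(i,j)\in\Z_{\ge0}^2:ix+jy\le t\}$ and $\chi(C)=1+C\cdot(C-K)/2$. In finite type, $\nu\in U$ if and only if $N_\nu(\omega\cdot C)\ge\chi(C)$ for all vectors $C$ with nonnegative integer entries. (This is the sharpness of ECH capacities.)
\end{itemize}

Call $\bE$ \textbf{live} at $z$ if $c_X(z)=\mu_\bE(z)>\vol(z)$. Since $|\bm|^2=C^2+1\le t^2/V+1$, the Cauchy--Schwarz inequality gives
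\begin{equation}\label{eq:tbound}
\bm\cdot\bw(x,y)\ge t>0\quad\Longrightarrow\quad t^2(V-xy)\le Vxy .
\end{equation}
So for each $\delta>0$, only finitely many ordered classes exceed $(1+\delta)\vol$ anywhere. In particular, $c_X$ is piecewise linear where it exceeds $\vol$. We call its nonsmooth points there \textbf{corners}.

Finally, central symmetry of the rectangle $[0,I]\times[0,J]$ gives, for integers $I,J\ge0$,
\begin{equation}\label{eq:rect}
N_\nu\big((Ix+Jy)/2\big)\ge\lceil(I+1)(J+1)/2\rceil .
\end{equation}

\begin{lemma}\label{lem:side}
Let $a$ be irrational and $O(X)=0$, and suppose that $c_X$ has finitely many corners on one side of $a$. Then on that side, near $a$, either $c_X=\vol$, or $c_X=\mu_\bE=(i+jz)/t$ for a single class $\bE$, with $t=i\alpha+j\beta$.
\end{lemma}

\begin{proof}
Take an open interval $I$ without corners that ends at $a$. The function $c_X$ is linear on each component of $I\cap\{c_X>\vol\}$. As $\vol$ is concave, $c_X$ cannot meet $\vol$ at both ends of a component. So either $c_X=\vol$ near $a$, or $c_X$ is linear and exceeds $\vol$ on all of $I$.

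In the second case choose $z_n\to a$ and classes $\bE_n$ that are live near $z_n$. By (R2), $\bE_n$ stays live from $z_n$ to one end of $I$. If that end is $a$, we are done. Otherwise almost all $\bE_n$ are live at the midpoint of $I$, so one class occurs infinitely often, and it is live on $I$.
\end{proof}

\subsection{Corner blowups and perfect curves}\label{ss:corner}

In finite type, $\omega$ is a class on $S=\CP^1\times\CP^1$ or on an $n$-fold blowup $S=S_n$ of $\CP^2$, and it is positive on exceptional classes. In infinite type we use a long truncation of $\omega$ on $S_n$, and the formulas below hold with the $P$ and $V$ of that truncation.

For a class $C$ on $S$ put $t=\omega\cdot C$ and $v(C)=C-t\omega/V$. The form is negative definite on $\omega^\perp$, and we write $|v(C)|^2=t^2/V-C^2$. Only finitely many integral classes with $C^2\ge-1$ have $|t|$ below a given bound.

Choose the complex structure so that $S$ has an irreducible nodal anticanonical curve $D$ that meets every other curve. On $\CP^1\times\CP^1$ any irreducible nodal anticanonical curve will do. For $S_n$, blow up smooth points of a nodal cubic which, together with the hyperplane class, are independent in its Picard group.

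A \textbf{corner blowup} $\pi:Y\to S$ blows up the node of $D$, and then successively blows up nodes of the preimage of $D$. That preimage is an anticanonical cycle, the \textbf{boundary}. It consists of the strict transform $D_0$ and curves $D_\rho$, indexed by the interior rays $\rho=(q,p)$ of a unimodular subdivision of the quadrant. Both axes correspond to $D_0$, and blowing up a corner inserts the sum of its two rays.

For a function $\phi$ on the quadrant with $\phi(1,0)=\phi(0,1)$, put $D_\phi=\phi(1,0)D_0+\sum\phi(\rho)D_\rho$. For example, $\pi^*D=D_{x+y}$. Let $d=K_S^2-2$, and extend the values of $\phi$ on the rays linearly over the cones. Then
\begin{equation}\label{eq:bend}
\begin{aligned}
D_\phi\cdot D_\rho&=k&&\text{if $\phi$ changes by $k(qy-px)$ as the slope increases past $p/q$},\\
D_\phi\cdot D_0&=d+s+s'&&\text{if $\phi=x+sy$ near $(1,0)$ and $\phi=s'x+y$ near $(0,1)$}.
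\end{aligned}
\end{equation}
The first is the usual toric formula, and the second follows by comparison with $\pi^*D$.

For $\nu=(x,y)$ define
\[
A(\nu)=\pi^*\omega-\sum_\rho\min(px,qy)D_\rho .
\]
In the basis of total transforms this is a truncation of $(\omega,\bw(\nu))$, padded with zeros, because the blowups leading to $\nu$ perform the Euclidean algorithm \cite{Mc09}. Suppose $\nu=u_1\rho_1+u_2\rho_2$ with $u_i\ge0$ and $\rho_1,\rho_2$ adjacent interior rays, or that $\nu=u_1\rho_1$ and $u_2=0$. Then
\begin{equation}\label{eq:A}
A(\nu)^2=V-xy+u_1u_2,\qquad A(\nu)\cdot D_{\rho_i}=u_i,\qquad A(\nu)\cdot D_0=P-x-y,
\end{equation}
and $A(\nu)$ vanishes on the other boundary components.

An irreducible curve not in the boundary is \textbf{interior}. It meets the boundary, so by adjunction it either has nonnegative square or is a $(-1)$-curve meeting the boundary once. Exceptional classes are effective by Riemann--Roch, and $(-1)$-curves represent exceptional classes. Hence, in finite type,
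\begin{equation}\label{eq:nef}
\text{if }x+y\le P:\qquad \nu\in U\iff A(\nu)\text{ is nef on all sufficiently large }Y .
\end{equation}
The implication from left to right holds on every $Y$, and also in infinite type. We often use that an effective divisor is nef once it is nonnegative on its own components.

A \textbf{perfect curve} with center $p/q$ is an interior $(-1)$-curve $\bE$ that meets $D_{(q,p)}$. Further corner blowups do not affect it. With $C=\pi_*\bE$, its class is $(C,\bw(q,p))$. This gives \eqref{eq:perfect} and
\begin{equation}\label{eq:EE}
A(\nu)\cdot\bE=t-\min(px,qy),\qquad \bE\cdot\bE'=C\cdot C'-\min(pq',p'q).
\end{equation}
The remaining interior $(-1)$-curves meet $D_0$ and come from exceptional curves of $S$. In finite type their areas are bounded away from zero.

Let $\Gamma$ be any class on $Y$, with $C=\pi_*\Gamma$, and let $A=A(\nu)$. Then $\Gamma-tA/V$ is the orthogonal sum of $\pi^*v(C)$ and a combination of the $D_\rho$. Squaring gives
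\begin{equation}\label{eq:error}
|v(C)|^2+t^2A^2/V^2\le 2t\,(A\cdot\Gamma)/V-\Gamma^2 .
\end{equation}

\subsection{Rulings of small area}

A \textbf{ruling} is a morphism to $\CP^1$ whose general fiber is $\CP^1$.

\begin{lemma}\label{lem:ruling}
Let $A$ be a nef real class with $-K_Y\cdot A>0$ on a smooth rational surface $Y\ne\CP^2$. Then $Y$ has a ruling whose fiber $F$ satisfies $A\cdot F\le3A^2/(-K_Y\cdot A)$. In particular, if $A^2=0$, then $A$ is a multiple of $F$.
\end{lemma}

\begin{proof}
Suppose $A^2>0$. We run the minimal model program with scaling; see \cite[Chapter 1]{KM} for the cone theorem. Each $K_Y$-negative extremal ray is spanned by a $(-1)$-curve, by the fiber of a minimal ruled surface, or by a line in $\CP^2$. By the Hodge index theorem, one such curve $R$ minimizes $h=A\cdot R/(-K_Y\cdot R)$, and then $A+hK_Y$ is nef. If $R$ is a $(-1)$-curve, contract it, push $A$ forward, and repeat.

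The numbers $h$ do not decrease. For the last one, $A+hK_Y$ is therefore the sum of a nef class and an effective class on the original surface. Pairing with $A$ gives $h\le A^2/(-K_Y\cdot A)$. The last $R$ is a fiber of area $2h$ or a line of area $3h$. In the second case, use the pencil of lines through a blown-up point.

If $A^2=0$, apply this to $A+\epsilon H$ with $H$ ample. Then $(A+\epsilon H)\cdot F=O(\epsilon)$. So $F$ ranges over a finite set of classes, and one of them has $A\cdot F=0$.
\end{proof}

\begin{lemma}\label{lem:perimeter}
Suppose that $(b;c_1,c_2,\dots)$ has infinitely many positive entries, has square zero, and has all truncations in $\Kk$. Then $\sum c_i\ge3b$.
\end{lemma}

\begin{proof}
Order the $c_i$ decreasingly and suppose $\eta=3b-\sum c_i>0$. The $N$th truncation is nef on $S_N$, and its square is at most $c_{N+1}\sum_{i>N}c_i$. Lemma \ref{lem:ruling} gives a fiber $F$ of area at most $3c_{N+1}\sum_{i>N}c_i/\eta$. For large $N$ this is less than $c_{N+1}$, so the exceptional class $(F,1)$ has negative area.
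\end{proof}

\section{Staircases do not accumulate at rational points}\label{s:rat}

We prove Theorem \ref{thm:norat}. Let $a=p/q$ and $\rho=(q,p)$. We may assume $O(X)=0$. Lemma \ref{lem:perimeter}, applied to $(\omega,\bw(\nu_0))$, shows that $X$ has finite type.

Let $Y$ be the smallest corner blowup containing $D_\rho$. By \eqref{eq:A}, \eqref{eq:nef} and Lemma \ref{lem:ruling}, we can scale $\omega$ so that $A(\nu_0)$ is the fiber class $F$ of a ruling. Then $\omega$ is integral, $F\cdot D_\rho=2$, $\nu_0=2\rho$ and $V=4pq$.

The rest of the boundary is a chain in a single fiber $\Phi$, and its ends have multiplicity one. The other components of $\Phi$ are perfect curves $\bE_k$ with centers different from $a$. Write $\Phi=D_\psi+\sum n_k\bE_k$, with $\psi$ linear on the cones of $Y$. Then $\psi=|qy-px|$ on the two cones adjacent to $\rho$, and $\psi>0$ away from $\rho$. The same formula describes the pullback of $\Phi$ to any further corner blowup.

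\subsection{The $z$-values below $a$}

Let $\nu=(x,y)$ be close to $\nu_0$, with rational slope in $[1,a)$ and $xy\le V$. Then $x+y\le P$. On a corner blowup containing the ray of $\nu$, write $A(\nu)=\Phi+(A(\nu)-A(\nu_0))$. For a ray $(q',p')$ in the two cones of $Y$ adjacent to $\rho$, the coefficient of $D_{(q',p')}$ is
\[
p'q+q'p-\min(p'x,q'y)\ge\sqrt{p'q'}\,\big(\sqrt V-\sqrt{xy}\big)\ge0 .
\]
On the other rays it is at least $\psi(q',p')-(p'+q')|\nu-\nu_0|>0$. So $A(\nu)$ is effective, and by \eqref{eq:A} it is nef as soon as it is nonnegative on the $\bE_k$. Hence $c_X=\max(\vol,\mu_{\bE_k})$ just below $a$, and there is no ascending staircase.

\subsection{The $z$-values above $a$}

\textbf{Case 1:} for some $c>0$ we have $c_X(z)\ge\vol(z)+c(z-a)$ just above $a$.

Let $\bE=(C,\bm)$ be live at $z=a+\delta$, and put $\nu=(1,z)/c_X(z)$. Then $|\nu-\nu_0|=O(\delta)$, and \eqref{eq:tbound} gives $t=O(\delta^{-1/2})$. Since $C^2\ge-1$, also $\sum m_i=-K\cdot C-1=O(\delta^{-1/2})$. Each entry of $\bw(\nu)-\bw(\nu_0)$ is $O(\delta)$, because the weights that appear on $Y$ are linear in $\nu$ and the later ones are at most $qy-px$. Thus the integer
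\[
F\cdot\bE=\bm\cdot(\bw(\nu)-\bw(\nu_0))=O(\delta^{1/2})
\]
vanishes for small $\delta$.

The truncation $\bE'$ of $\bE$ to $Y$ then lies in $F^\perp$, so its square is $0$ or $-1$. In the first case $-K_Y\cdot\bE'=2$, and $\bE'=F$. In the second $-K_Y\cdot\bE'=1$, which leaves finitely many classes because $F^\perp/F$ is negative definite. So finitely many classes are live just above $a$, and there is no descending staircase.

\medskip\noindent
\textbf{Case 2:} there is no such $c$.

Parametrize the tangent to $xy=V$ at $\nu_0$ by $\nu_\tau=(2q(1-\tau),2p(1+\tau))$. Each single constraint in (R1) or (R3), other than the volume constraint, is linear in $\nu$ for slopes just above $a$. If it failed at $\nu_\tau$ for arbitrarily small $\tau>0$, it would be an equality at $\nu_0$ and would put us in Case 1. Hence
\begin{equation}\label{eq:dagger}
\text{each such constraint holds at $\nu_\tau$ for all sufficiently small $\tau>0$.}
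\end{equation}

\noindent\textbf{Claim:} $q=1$.

\begin{proof}
Suppose $q\ge2$. By \eqref{eq:dagger} and \eqref{eq:EE}, no $\bE_k$ has center above $a$. So $\psi=qy-px$ for all slopes above $a$, by \eqref{eq:bend}, and $D_0$ has multiplicity $q$ in $\Phi$. Let $D_+\ne D_0$ be the neighbor of $D_\rho$ of larger slope. For small $\tau>0$, the class $B=A(\nu_\tau)$ on $Y$ satisfies
\[
B\cdot F=B\cdot D_+=4pq\tau,\qquad B\cdot D_0=2(q-p)\tau<0,\qquad B\cdot\bE_k>0,
\]
and it vanishes on the other components of $\Phi$. In particular there is at least one $\bE_k$.

A fiber can be contracted onto any component of multiplicity one. Contract $\Phi$ toward $D_+$, stopping when the image of $D_0$ is a $(-1)$-curve, and let $e$ be the total transform of that curve. Then $\Phi-qe$ is effective, contains $D_+$, and does not contain $D_0$.

It also contains every $\bE_k$. Indeed, the $\bE_k$ and the boundary curves with slopes in $(0,a)$ form a connected set joining $D_0$ to $D_\rho$. This set has not been contracted to a point, since otherwise $F\cdot D_\rho\ge q+1>2$. Its image is therefore a union of fiber components other than the image of $D_0$.

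It follows that $B\cdot(\Phi-qe)>B\cdot F$. So $B\cdot e<0$, contradicting \eqref{eq:dagger}.
\end{proof}

Now fix $C$ as in (R3) with $\chi(C)\ge1$. Then $t=\omega\cdot C$ is a nonnegative integer. Put $J=\lfloor t/2p\rfloor$ and $I=t-pJ\ge pJ$. For very small $\tau>0$, the points counted by $N_{\nu_\tau}(t)$ are those with $2i+2pj<t$, and those with $2i+2pj=t$ and $pj\le i$. They all lie in $[0,I]\times[0,J]$, and points of the second kind have $2j\le J$. The involution $(i,j)\mapsto(I-i,J-j)$ sends $2i+2pj$ to $2t-(2i+2pj)$, so it does not exchange two distinct counted points. By \eqref{eq:dagger},
\[
\chi(C)\le\lceil(I+1)(J+1)/2\rceil .
\]
For every $\tau\in(0,1)$ we have $I(1-\tau)+pJ(1+\tau)\le t$, so \eqref{eq:rect} gives $N_{\nu_\tau}(t)\ge\chi(C)$. Thus $\nu_\tau\in U$.

Conversely, the exceptional class $(F,1)$ imposes $px+qy\le4pq$ just above slope $a$. So $c_X$ is linear there. This completes the proof of Theorem \ref{thm:norat}.\qed

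\section{Tight curves govern irrational accumulation points}\label{s:irr}

Throughout this section, $a$ is irrational, $O(X)=0$, and $A=A(\nu_0)$. We take $Y$ large enough that $\nu_0$ lies between two interior rays. Then $A$ is nef and $A^2>0$, so $A^\perp$ is negative definite.

It follows that tight curves are pairwise disjoint. In finite type there are at most $b_2(S)$ of them. Indeed, if $Y$ has $N$ interior rays, then $A^\perp$ has dimension $b_2(S)+N-1$ and contains $N-1$ boundary components, and distinct irreducible curves in $A^\perp$ are linearly independent.

\subsection{Proof of Proposition \ref{prop:tight}}

Let $\bE$ be an exceptional class with $A\cdot\bE=0$ and $\mu_\bE=(i+jz)/t$ near $a$. Represent it by an effective divisor on $Y$; all components of this divisor lie in $A^\perp$. Let $n_0$ be the multiplicity of $D_0$, and let $n_k$ be those of the tight curves. Computing $A(\nu)\cdot\bE=t-ix-jy$ from \eqref{eq:A} and \eqref{eq:EE} gives
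\begin{equation}\label{eq:ij}
i=n_0+\sum_{\text{left}}n_kp_k,\qquad j=n_0+\sum_{\text{right}}n_kq_k .
\end{equation}
In infinite type $n_0=0$, because a truncation of $\omega$ has perimeter greater than $\alpha+\beta$.

(i) A point with $xy=V$ and irrational slope in $(1,a)$ has $x+y<P$, so it is not in $U$ by Lemma \ref{lem:perimeter}. Lemma \ref{lem:side} then gives $c_X=\mu_\bE\ge\vol$ just below $a$. Comparing derivatives at $a$ gives $i\ge ja$, so $i>j$. By \eqref{eq:ij} there is a left tight curve.

(ii) Apply Lemma \ref{lem:side} above $a$. If $c_X=\mu_\bE$, then $j>0$. So \eqref{eq:ij} gives $i\ge j=n_0>0$, and $X$ has finite type.

If $c_X=\vol$, take a large convergent $p/q>a$ and the point $\nu=g(q,p)$ with $xy=V$. Here $g$ has order $1/q$, while $P-x-y=O(q^{-2})$. So $P-x-y+g>0$, and Lemma \ref{lem:perimeter} again shows that $X$ has finite type.

In both cases $c_X(z)\le(1+z)/P$ just above $a$. That is, $(\alpha-s,\beta+s)\in U$ for $0\le s\le\epsilon\alpha$, for some $\epsilon\in(0,1)$. Given a curve as in $(*)$, put $\sigma=p\alpha-q\beta$ and $s=\epsilon\sigma/(p+q)$. Then \eqref{eq:perfect} gives $t-q\beta\ge qs\ge\epsilon\sigma/(a+3)$.\qed

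\subsection{Proof of Theorem \ref{thm:structure}}\label{ss:structure}

We find rulings of small area, and show that $D_0$ makes up a definite share of a fiber.

Scale so that $\alpha=1$. Let $p_n/q_n$ be the convergents of $a$, and put $\sigma_n=|q_na-p_n|$, so that $1/(2q_{n+1})<\sigma_n<1/q_{n+1}$. Let $Y_n$ be the smallest corner blowup containing the rays $(q_{n-1},p_{n-1})$ and $(q_n,p_n)$. On $Y_n$ we have $A^2=\sigma_{n-1}\sigma_n$ and $-K_{Y_n}\cdot A=\sigma_{n-1}+\sigma_n$. Lemma \ref{lem:ruling} and \eqref{eq:error} give a ruling with
\[
f:=A\cdot F\le3\sigma_n,\qquad t_F:=\omega\cdot\pi_*F\le2Vf/A^2\le12Vq_n .
\]

The boundary has degree two over the base. Its horizontal part is thus two sections or one bisection, and the rest lies in at most two fibers. If two sections are adjacent, blow up their common corner. Every neighbor of a horizontal component now has multiplicity one in its fiber, and all interior rays have slope at most $a+2$.

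Let $\psi$ be the piecewise linear function that records the multiplicity of each vertical boundary component in its fiber, and is zero on horizontal ones. On each cone, $\psi$ is a nonzero integral linear function $\ell$. We follow $\ell$ from the cone containing $\nu_0$ to the $y$-axis.
\begin{itemize}
\item On the first cone, $0\le\ell(\nu_0)\le f$, by \eqref{eq:A} and the nefness of $A$.
\item At a horizontal ray, $\ell$ changes to $-\ell$.
\item At a vertical ray $(q,p)$, by \eqref{eq:bend}, $\ell$ changes by $-\sum n_\bE\,(qy-px)$. The sum is over the perfect curves of center $p/q$ in that fiber, and $n_\bE$ denotes multiplicity. By $(*)$, the value $\ell(\nu_0)$ changes by at most $\sum n_\bE\,(A\cdot\bE)/\theta$.
\end{itemize}
The changes of the last kind total at most $2f/\theta$. On the final cone, $\ell=my-kx$ with $m=\psi(0,1)$ and $k\in\Z$. Hence
\begin{equation}\label{eq:approx}
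|ma-k|\le c\,\sigma_n,\qquad c=3+6/\theta .
\end{equation}
For large $n$ this forces $m\ge1$. So $D_0$ lies in a fiber $\Phi$, with multiplicity $m$.

\medskip\noindent\textbf{Claim:} $m/q_n$ is bounded away from zero along a subsequence.

If the partial quotients of $a$ are unbounded, then $c\sigma_n<\sigma_{n-1}$ for infinitely many $n$. For these $n$, \eqref{eq:approx} and the best approximation property of convergents give $m\ge q_n$. If they are bounded, then $|ma-k|\ge c'/m$ for some $c'>0$, and \eqref{eq:approx} gives $m\ge c'q_n/c$. This proves the claim.

\medskip
Pass to this subsequence, so that $t_F=O(m)$. The interior components $\bE$ of $\Phi$ have $A\cdot\bE\le f\to0$, so they are perfect curves for large $n$. Pushing $\Phi$ to $S$ gives
\begin{equation}\label{eq:push}
\pi_*F=mD+\sum n_\bE C_\bE,\qquad\sum n_\bE t_\bE\le t_F=O(m).
\end{equation}
Only finitely many perfect curves have bounded $t_\bE$. So the least $t_\bE$ among the components that are not tight tends to infinity. By \eqref{eq:error}, $|v(C_\bE)|/t_\bE\to0$ uniformly over these components, and $|v(\pi_*F)|$ is bounded.

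Apply $v$ to \eqref{eq:push}, divide by $m$, and pass to a limit of the bounded coefficients $n_\bE/m$ of the tight curves. We obtain $v(D+\sum\lambda_kC_k)=0$ with $\lambda_k\ge0$. The class $D+\sum\lambda_kC_k$ has positive area, so this is \eqref{eq:structure}.\qed

\subsection{Proof of Theorem \ref{thm:desc}}\label{ss:desc}

Order the tight curves $\bE_k$, with rays $\rho_k=(q_k,p_k)$, so that their centers satisfy $z_1\le\dots\le z_r<a$. Put
\[
\gamma=a-d,\qquad\Lambda=\alpha/\kappa-1,\qquad\ell_z=y-zx .
\]
Define integral operators of determinant one on linear functions by
\[
R(sx+s'y)=s'x-(s+ds')y,\qquad T_k\ell=\ell-\ell(\rho_k)(q_ky-p_kx),\qquad M=T_r\cdots T_1R .
\]
Note that $R\ell_z=x+(z-d)y$.

\medskip\noindent\textbf{Step 1: $\ell_a$ is an eigenvector of $M$.}
By \eqref{eq:structure}, $A/\kappa=D_\phi+\sum\lambda_k\bE_k$, where
\begin{equation}\label{eq:phi}
\phi=x+y+\sum\lambda_k\min(p_kx,q_ky)-(1+\Lambda)\min(ax,y).
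\end{equation}
Pairing \eqref{eq:structure} with $\omega$ gives
\begin{equation}\label{eq:aL}
a\Lambda=1+\sum\lambda_kp_k .
\end{equation}
So $\phi=\ell_a$ for slopes above $a$, and $\phi=-\Lambda\ell_a$ for slopes in $[z_r,a]$. Since $A\cdot D_0=0$, \eqref{eq:bend} gives $\phi=R\ell_a=x+\gamma y$ for slopes in $[0,z_1]$. Since $A\cdot\bE_k=0$, we have $\lambda_k=\phi(\rho_k)$, so crossing $\rho_k$ applies $T_k$. Therefore
\[
M\ell_a=-\Lambda\ell_a .
\]
The function $\phi(1,z)$ is concave on $[0,a]$, with end values $1$ and $0$. It is thus positive on $[0,a)$, and every $\lambda_k$ is positive. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:numerics}
{\rm(i)} Each tight curve has $a(p_kq_k-1)<p_k^2$. If some $p_k=1$, then $d\le2$.

{\rm(ii)} If $r=p_1=q_1=1$, then $K^2=4$ and $X$ is equivalent to $Z_{\alpha,\beta}$. Otherwise $\Lambda>2$, and moreover $\Lambda>a$ when $\gamma<0$.
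\end{lemma}

From now on we exclude the case $r=p_1=q_1=1$.

\medskip\noindent\textbf{Step 2: construction of the steps.}
Let $z$ be rational and slightly greater than $a$. Then $M\ell_z$ is a negative multiple of some $\ell_{z^*}$. The map $z\mapsto z^*$ fixes $a$ with derivative $\Lambda^{-2}$, so $a<z^*<z$.

Define a continuous function $\phi_z$ as follows. It is $T_k\cdots T_1R\ell_z$ for slopes in $[z_k,z_{k+1}]$, where $0\le k\le r$, $z_0=0$ and $z_{r+1}=z^*$. It is zero for slopes in $[z^*,z]$, and is $\ell_z$ above $z$. For $z$ close to $a$, it is positive outside $[z^*,z]$.

Take $Y$ containing the $\rho_k$, the rays of slopes $z^*$ and $z$, and at least one ray between the last two. By \eqref{eq:bend}, the effective divisor
\[
G=D_{\phi_z}+\sum\phi_z(\rho_k)\bE_k
\]
is positive on the boundary curves of slopes $z^*$ and $z$. It vanishes on all other boundary curves and on the $\bE_k$. So $G$ is nef, $G^2=0$ and $-K_Y\cdot G>0$. By Lemma \ref{lem:ruling}, $G$ is a multiple of a fiber class.

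The boundary curves with slopes in $(z^*,z)$ form a chain in one fiber. The chain is contracted by $\pi$, so it is not the whole fiber, and its two neighbors are horizontal. Hence an interior component $\bE$ of the fiber meets it. This is a perfect curve with center $p/q\in(z^*,z)$. Since $G\cdot\bE=0$, it is disjoint from the $\bE_k$, and so $C\cdot C_k=p_kq$. By \eqref{eq:structure} and \eqref{eq:aL},
\begin{equation}\label{eq:step}
t=\kappa(p+a\Lambda q).
\end{equation}
Thus $c_X(z)\ge g(z):=z/(\kappa(z+a\Lambda))$ along a sequence of centers decreasing to $a$.

\medskip\noindent\textbf{Step 3: the steps are visible.}
We have $g(a)=1/\alpha$ and $ag'(a)/g(a)=\Lambda/(1+\Lambda)$. Suppose that there is no descending staircase, and apply Lemma \ref{lem:side}. For $\vol$ the same logarithmic derivative is $1/2$, which is too small. So $c_X=\mu_\bE=(i+jz)/t$ just above $a$, and comparing derivatives gives
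\begin{equation}\label{eq:contra}
ja/i\ge\Lambda .
\end{equation}
By \eqref{eq:ij}, $i\ge j=n_0>0$. If $\gamma<0$, this already contradicts $\Lambda>a$.

Let $\gamma>0$, and represent $\bE$ by an effective divisor on one of the surfaces $Y_n$ of Section \ref{ss:structure}. There $D_0^2=K_S^2-4-\lfloor a\rfloor$, so $-K_{Y_n}\cdot D_0=-\lfloor\gamma\rfloor$. The other boundary curves in $A^\perp$ have square at most $-2$, so $-K_{Y_n}$ is nonpositive on them.

As $-K_{Y_n}\cdot\bE=1$, some component of $\bE$ is a $(-1)$-curve. By negative definiteness, it either equals $\bE$ or is orthogonal to $\bE$. In the second case $\bE$ is pulled back from its contraction. Repeating this contracts all components of $\bE$ in turn.

Let $e$ be the total transform of the image of $D_0$ at the moment it is contracted. Then $\bE-je$ is effective, $e$ contains $D_0$ once, and $-K_{Y_n}\cdot e=1$. So $e$ contains at least $1+\lfloor\gamma\rfloor$ tight curves, counted with multiplicity. With $p_*=\min p_k$, \eqref{eq:ij} gives
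\[
i/j\ge1+p_*(1+\lfloor\gamma\rfloor).
\]
If $p_*\ge2$, Lemma \ref{lem:numerics}(i) gives $a<p_*^2/(p_*-1)\le p_*+2$. If $p_*=1$, it gives $\gamma\ge a-2$. In both cases $i/j\ge\max(2,a-1)\ge a/2$. Since $\Lambda>2$, this contradicts \eqref{eq:contra}.\qed

\section{All of the exceptions occur}\label{s:exceptions}

\subsection{Proof of Proposition \ref{prop:nodesc}}

Let $\omega=-K$, so that $P=V$. Take $\nu$ with $x+y=P$ and slope at least $a$; then $xy\le P$. The class $A(\nu)$ is represented by a boundary divisor, with coefficient one on $D_0$ and coefficient
\[
p+q-\min(px,qy)\ge(p+q)(1-xy/P)\ge0
\]
on $D_{(q,p)}$. It is nef by \eqref{eq:A}, so $c_X(z)\le(1+z)/P$ for $z\ge a$. Here $a+1/a=d$, so $D_0$ has square $K_S^2-4-\lfloor a\rfloor=-1$ on $Y_n$. This exceptional class gives the reverse inequality near $a$. (The cases of the ball and $H_{1/3}$ are in \cite{MS} and \cite{MPW}; compare also \cite{Evans}.)

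Now consider $Z_{\alpha,\beta}$ with any irrational $\beta/\alpha>1$. Put $F=(1;1,0,0,0,0)$ and $G=(2;0,1,1,1,1)$. These classes are nef, $F\cdot G=2$, $F+G=-K$, and $\omega=(\beta F+\alpha G)/2$. In particular $P=\alpha+\beta$ and $V=\alpha\beta$.

A class $C$ as in (R3) with $\chi(C)\ge1$ is effective, so $I=G\cdot C$ and $J=F\cdot C$ are nonnegative. The Hodge index theorem gives $C^2\le IJ$. Therefore
\[
\chi(C)\le\lceil(I+1)(J+1)/2\rceil,\qquad \omega\cdot C\ge(I\alpha+J\beta)/2,
\]
with equality in the second. Let $k=\lfloor a\rfloor$. As long as $I<kJ$, replacing $(I,J)$ by $(I+k,J-1)$ preserves both inequalities. So we may assume $I\ge kJ$. Then \eqref{eq:rect} and (R3) show that $(\alpha-s,\beta+ks)\in U$ for $0\le s<\alpha$. In particular $O(Z_{\alpha,\beta})=0$.

Conversely, $\chi(kF+G)=3k+2=N_\nu(kx+y)$ when $k<y/x<k+1$. So (R3) forces $kx+y\le k\alpha+\beta$ at those slopes. Hence $c_X(z)=(k+z)/(k\alpha+\beta)$ just above $a$.\qed

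\medskip
The class $(F,1)$ gives $c_X=1/\alpha$ on $[1,a]$. So $Z_{\alpha,\beta}$ has no staircase at all.

\subsection{Proof of Theorem \ref{thm:rank}}

(i) Necessity is part of Theorem \ref{thm:main}. For sufficiency we use only that $b_2(S)\le2$. Suppose that $a$ is irrational, $O(X)=0$, and there is no staircase. By Proposition \ref{prop:tight}(i) there is a left tight curve, with class $C$. Since $K^2\ne4$, Proposition \ref{prop:tight}(ii) and Theorems \ref{thm:structure} and \ref{thm:desc} show that there is also a right tight curve, with class $C'$. The two are disjoint, so \eqref{eq:EE} gives
\[
v(C)\cdot v(C')=pq'-(p\alpha)(q'\beta)/V=0 .
\]
The numbers $|v(C)|^2=1-pq+p^2/a$ and $|v(C')|^2=1-p'q'+q'^2a$ are irrational, hence nonzero. This is impossible because $\dim\omega^\perp\le1$.

(ii) From $s^2=3s-1$ we get $\alpha=3$ and $\beta=16+s$. Also
\[
\bw(\nu_0)=\big(3^{\times5},(1+s)^{\times2},\bw(1-2s,1+s)\big).
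\]
We apply Cremona moves to $(\omega,\bw(\nu_0))$, omitting the unchanged tail $\bw(1-2s,1+s)$:
\begin{align*}
&(8+s;4+s,3^{\times5},(1+s)^{\times3})\sim(6+s;3^{\times3},2+s,(1+s)^{\times3},1^{\times2})\\
&\quad\sim(3+2s;2+s,(1+s)^{\times3},1^{\times2},s^{\times3})\sim(2+s;1+s,1^{\times3},s^{\times3})\\
&\quad\sim(1+s;1,s^{\times4})\sim(1;1-s,s^{\times2})\sim(1-s;1-2s).
\end{align*}
With the tail restored, this is $(1-s;\bw(1-2s,2-s))$. That vector is a multiple of $(\varphi^2;\bw(1,\varphi^4))$, where $\varphi$ is the golden ratio. The embedding function of the unit ball equals $\varphi^2$ at $\varphi^4$ \cite{MS}, so $O(X)=0$ by (R1).

On $[5,6]$, the exceptional classes $(3;2,1,1^{\times5})$ and $(3;2,0,1^{\times6})$ give the obstructions $1/\alpha$ and $z/\beta$. By the monotonicity of $c_X$ and $c_X/z$, we get $c_X=\max(1/\alpha,z/\beta)$ there. As $5<a<6$, there is no staircase.\qed

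\section{There is a staircase of infinite type}\label{s:infinite}

Call a weight vector on $S_n$ \textbf{good} if it is positive on exceptional classes, satisfies the hypotheses of Theorem \ref{thm:desc}, and is not in the case $r=p_1=q_1=1$. A good vector has a descending staircase.

\begin{lemma}\label{lem:extend}
If $\omega$ is good on $S_n$, then there are good vectors on $S_{n+1}$ arbitrarily close to $(\omega,0)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Let $b=3(7+\sqrt5)/44$. By \cite[Theorem 1]{ICERM}, $H_b$ has a descending staircase, so it has no right tight curve. The class $(3;2,1^{\times6})$ has $t=6\alpha$ and $(i,j)=(6,0)$, so \eqref{eq:ij} gives a left tight curve. Since $\omega^\perp$ is a negative definite line and $v(D)\cdot v(C_1)=q_1-p_1/a>0$, \eqref{eq:structure} holds. As $K^2=8$, the vector $(1;b)$ is good.

Start from the moment trapezoid $\Omega_1$ of $H_b$, and apply Lemma \ref{lem:extend} repeatedly. Each new vector is realized by a Delzant polygon $\Omega_{n+1}$: move the edges of $\Omega_n$ slightly, and cut a small corner away from the origin. We can arrange $(1-\epsilon_n)\Omega_n\subset\Omega_{n+1}\subset(1+\epsilon_n)\Omega_n$, with $\epsilon_n$ as small as we wish.

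By Lemma \ref{lem:side}, the function of $\Omega_n$ has infinitely many corners. So there are $n$ disjoint compact intervals on each of which it exceeds $\vol$ and is not linear. These conditions are open. If the $\epsilon_n$ decrease fast enough, the $\Omega_n$ converge to a convex region $\Omega$ for which all of these conditions persist, and in which every edge keeps positive length. Then $\Omega$ has infinitely many edges, so it has infinite type. Its function has a corner in each of the chosen intervals.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:extend}]
We keep the notation of Section \ref{ss:desc}. Let $\bE_{r+1}$ be a curve from Step 2, with center $p/q$ very close to $a$. Blow up a very general point of $D$. This leaves the $\bE_k$ unchanged and lowers $d$ by one, which adds $y$ to $R\ell_z$.

Let $\xi$ be the piecewise linear function with successive pieces $T_k\cdots T_1(y)$, $0\le k\le r$. Regard $\xi$ and $\phi$ as functions of the slope. Since $\det T_k=1$, we have $\phi\xi'-\phi'\xi=1$ on $[0,a]$. As $\xi(0)=0$, it follows that $\xi\ge0$ there, and $\xi(a)=1/\Lambda$.

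Put $h(z,z')=(M\ell_z)(1,z')+\xi(z')$. Near $(a,a)$ this is close to $1/\Lambda$. The operator $M'$ built from the new $d$ and from $\bE_1,\dots,\bE_{r+1}$ satisfies
\[
(M'\ell_z)(1,z)=h(z,z)-q(qz-p)\,h(z,p/q).
\]
This is positive at $z=p/q$ and negative at $z=p/q+2/q^2$. At a root $a'$ between them we have $M'\ell_{a'}=-\Lambda'\ell_{a'}$, where
\[
\Lambda'=\frac{h(a',p/q)}{a'-p/q}>2 .
\]
Thus $M'\in SL_2(\Z)$ is hyperbolic, and $a'$ is irrational.

Let $\phi'$ equal $\ell_{a'}$ above slope $a'$, and be given by the partial products of $M'$ applied to $\ell_{a'}$ below it. Up to slope $p/q$ it is close to $\phi+\xi$, so it is positive except at slope $a'$. Put
\[
\lambda_k'=\phi'(\rho_k),\qquad\omega'=-K_{S_{n+1}}+\sum_{k=1}^{r+1}\lambda_k'C_k,\qquad(\alpha',\beta')=(1+\Lambda')(1,a').
\]
Then \eqref{eq:phi} holds for the primed data, because both sides have the same bends and the same values on the axes. Comparing coefficients gives \eqref{eq:aL} as well.

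The class $A(\alpha',\beta')$ of $\omega'$ is therefore the effective divisor $D_{\phi'}+\sum\lambda'_k\bE_k$. It vanishes on $D_0$ and on the $\bE_k$, is nonnegative on the boundary, and is positive on every other interior curve. In particular it is nef. The vanishing on $D_0$ gives $P'=\alpha'+\beta'$, and then \eqref{eq:aL} gives $\omega'^2=\alpha'\beta'$. So $\omega'$ is good, with tight curves $\bE_1,\dots,\bE_{r+1}$.

As $p/q\to a$, the $\lambda_k'$ with $k\le r$ stay bounded, while $\lambda'_{r+1}\to\infty$. By \eqref{eq:step}, $t^2/pq\to V$ for $\bE_{r+1}$, so $v(C_{r+1})/t\to0$. Hence a rescaling of $\omega'$ tends to $(\omega,0)$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:numerics}}\label{app}

(i) A left tight curve has
\[
|v(C)|^2=1-pq+p^2/a,\qquad|v(D)|^2=a+1/a-d,\qquad v(D)\cdot v(C)=q-p/a .
\]
The first number is irrational, hence positive, which gives $a(pq-1)<p^2$. The Cauchy--Schwarz inequality expands to
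\begin{equation}\label{eq:CS}
(1-pq)a^2+\big(p^2-q^2+d(pq-1)\big)a+1+pq-dp^2\ge0 .
\end{equation}
If $p=1$, then $a(q-1)<1$ forces $q=1$, and \eqref{eq:CS} reads $d\le2$.

(ii) Write $(q,p)=\rho_1$, so that $\lambda_1=q+\gamma p$. Comparing the coefficients of $y$ in the pieces of $\phi$ gives
\begin{equation}\label{eq:Lbound}
\Lambda=\sum\lambda_kq_k-\gamma\ge q^2+\gamma(pq-1),
\end{equation}
with equality exactly when $r=1$. Since $\Lambda+1/\Lambda=-\operatorname{tr}M$ is an integer, $\Lambda>1$ implies $\Lambda>2$.

\medskip\noindent\textbf{Case $pq=1$, $r=1$.} Here $\Lambda=1$, and \eqref{eq:aL} gives $a=2+\gamma$. So $d=2$, $S=S_5$, and $\omega=\frac\alpha2(-K+(a-1)C_1)$. The ten classes on $S_5$ with $C^2=0$ and $-K\cdot C=2$ are all Cremona equivalent to $(1;1)$. Hence $\omega$ is equivalent to $Z_{\alpha,\beta}$.

\medskip\noindent\textbf{Case $pq=1$, $r>1$.} By \eqref{eq:Lbound}, $\Lambda>1$, and so $\Lambda>2$. If $\gamma<0$, then $a<d\le2<\Lambda$.

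\medskip\noindent\textbf{Case $pq>1$, $\gamma>0$.} Again \eqref{eq:Lbound} gives $\Lambda>1$.

\medskip\noindent\textbf{Case $pq>1$, $\gamma<0$.} We must show $\Lambda>a$. Since $d>a$ and $v(C_1)\ne0$, we have $4\le K^2\le8$. Put $\Delta=(p+q)^2-K^2(pq-1)$, which is nonnegative by the Hodge index theorem.

The quadratic in \eqref{eq:CS} has negative leading coefficient and discriminant $\Delta(\Delta-4)$. It is nonnegative at the irrational number $a$, so its discriminant is positive, and $\Delta\ge5$. Now $\Delta$ is a square modulo $K^2$, whereas none of $5,\dots,K^2-1$ is. Also $\Delta=K^2$ would make $pq$ divide $(p+q)^2$, which is impossible. Therefore
\[
Q:=\Delta-K^2=p^2-dpq+q^2\ge1 .
\]
If $q=1$, then $p<a<d$ would give $Q\le0$. So $q\ge2$, and part (i) gives $0<qa-p<p/(pq-1)\le1$. Concavity of $\phi(1,\cdot)$ on $[p/q,a]$ now yields
\[
\Lambda\ge\frac{q+\gamma p}{qa-p}=a+\frac{Q-(qa-p)^2}{q(qa-p)}>a .
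\]
This completes the proof.\qed

\end{document}
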